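# Growth of Tilting Modules in All Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a local description of tilting modules along nilpotent orbits, we derive a recursive inequality for their size. It holds for every simple algebraic group in all sufficiently large characteristics. Solving it gives $\dim T(\lambda)\le \exp(C(\log|\lambda|)^{d+1})$, where $d$ is the length of the longest chain of iterated nilpotent centralizers. We then show that the exponent is attained for $SL_n$, $n\ge4$, where it equals $\lfloor n/2\rfloor+1$. This determines the order of growth of the logarithm of the largest decomposition number for partitions with at most $n$ rows.

## 1. Introduction

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p$. For a dominant weight $\lambda=\sum\lambda_\varpi\varpi$, exactly one indecomposable summand of
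$$\bigotimes_\varpi T(\varpi)^{\otimes\lambda_\varpi}\tag{1.1}$$
contains the weight $\lambda$. This top summand is the tilting module $T(\lambda)$.

In characteristic zero the top summand is the image of a clasp. Following Elias [El], Bodish computed these idempotents in type $C_2$ by means of local intersection forms [Bod]. In characteristic $p$ the forms can vanish, and the top summand absorbs other summands. As Bodish points out, its character is then unknown even in rank two. The $p$-canonical basis gives an algorithm [AMRW], but does not indicate the size of the answer.

We ask how much of (1.1) the top summand occupies. The Weyl module gives a polynomial lower bound, and (1.1) gives an exponential upper bound. The billiards conjecture of Lusztig and Williamson [LW] predicted exponential growth for $SL_3$. Jensen's correction [Je] removed that prediction. However, the conjecture describes actual tilting characters only for weights up to about $p^3$, so it gives no upper bound as $\lambda\to\infty$.

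Our main result is a quasi-polynomial bound in every type, with the best possible exponent for $SL_n$, $n\geq 4$. The quantity which drives the argument is already visible in rank one.

### 1.1. Minimal complexes for $SL_2$

Every bounded complex $C$ of modules is quasi-isomorphic to a unique *minimal* complex of tilting modules, meaning one with no contractible summand. We write $C^i$ for its terms, and set $\|C\|=\sum_i\dim C^i$.

Tilting modules for $SL_2$ have polynomial dimension, by Donkin's tensor product formula [D]. Minimal complexes are larger. The following calculation is of a familiar kind; compare [EHP].

**Lemma 1.1.** *Let $p$ be odd and $x=2p^{s+1}-2$, with $s\geq 1$. The Weyl module $\Delta(x)$ for $SL_2$ satisfies $\|\Delta(x)\|\ge p^{s(s-1)/2}s^{-s}$.*

*Proof.* Tilting modules have no higher cohomology, so $\|\Delta(x)\|\ge\dim H^*(SL_2,\Delta(x))=\dim H^*(B,-x-2)$. This is the dimension of the weight $x+2$ part of $H^*(\mathbb G_a,k)$. That ring contains a polynomial ring on generators of weights $2p,2p^2,\ldots$ [J, I.4.27]. So it suffices to count partitions of $p^s$ into powers of $p$. For $1\le i\le s$, choose the multiplicity of $p^i$ freely in $[0,p^{s-i}/s]$, and complete with ones. ∎

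In higher rank, minimal complexes for the centralizers of nilpotent elements become part of the tilting modules themselves. This happens once for each $p$-adic digit of $\lambda$.

### 1.2. Main results

Fix Weyl group invariant Euclidean norms on weights. For a reductive group $K$, put
$$t_K(N)=\max_{|\lambda|\le N}\dim T(\lambda),\qquad f_K(N)=\max_{|\lambda|\le N}\|L(\lambda)\|,$$
using modules for the identity component $K^\circ$. Then $t_K\le f_K$.

For nilpotent $e\in\mathfrak g$, let $H_e$ be the reductive part of its centralizer. Define the *depth* of a reductive group as follows. A torus has depth $0$. The depth of $K$ is the largest depth of a simple factor of $K^\circ$. For simple $G$,
$$d(G)=1+\max_{e\ne0}d(H_e).$$
The depth is at most the rank. The standard tables of centralizers give the following values.

| $G$ | $SL_n$ | $Sp_{2n}$ | $Spin_n$, $n\ge5$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
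|---|---|---|---|---|---|---|---|---|
| $d(G)$ | $\lfloor n/2\rfloor$ | $n$ | $\lfloor (n+1)/3\rfloor$ | 2 | 4 | 4 | 5 | 6 |

**Notation.** From now on $p$ exceeds a bound depending only on the root system. We do not make this bound explicit. The letter $c$ denotes constants depending only on the root system. The letter $C$, when used as a constant, may also depend on $p$, as may implied constants.

**Theorem 1.2.** *For every simple $G$ and all $N\ge2$,*
$$t_G(N)\le f_G(N)\le\exp\big(C(\log N)^{d(G)+1}\big).$$

This follows from a recursion in which $e=0$ contributes $G$ itself, at weights smaller by a factor of about $p$.

**Theorem 1.3.** *For $N\ge 2$, with $e$ running over representatives of the nilpotent orbits,*
$$f_G(N)\le N^C\prod_e f_{H_e}(cN/p+C).$$

The centralizers in this inequality account for the true growth in type $A$.

**Theorem 1.4.** *For $n\ge4$ and all large $N$,*
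$$C^{-1}(\log N)^{\lfloor n/2\rfloor+1}\le\log t_{SL_n}(N)\le C(\log N)^{\lfloor n/2\rfloor+1}.$$

The closest earlier work is that of Achar and Hardesty [AH2]. They describe, orbit by orbit, the complexes on the nilpotent cone which arise from tilting modules. Section 2 adapts their idea to the Springer resolution, where the whole module is visible. For this we use the coherent model of Achar and Riche [AR] and the noncommutative resolution of Bezrukavnikov and Mirković [BM]. Passing from characteristic zero to large $p$ through Bott–Samelson objects is an idea from [AHR].

### 1.3. Applications

Let $\lambda,\mu$ be partitions of the same size with at most $n<p$ rows. The decomposition number $[S^\mu:D^\lambda]$ of the symmetric group equals $(T(\lambda):\Delta(\mu))$ [D, Er]. Both the number and the dimensions of the Weyl modules involved are polynomially bounded. Theorem 1.4 therefore gives the following.

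**Corollary 1.5.** *Fix $n\ge4$. The largest decomposition number $[S^\mu:D^\lambda]$, for partitions of size at most $N$ with at most $n$ rows, is $\exp\Theta\big((\log N)^{\lfloor n/2\rfloor+1}\big)$.*

**Example 1.6.** In type $C_2$, the tensor product (1.1) has dimension $4^a5^b$. The idempotent which replaces the $(a,b)$ clasp in characteristic $p$ has rank at most $\exp(C\log^3(a+b+2))$. The same bound holds in type $G_2$.

**Example 1.7.** Truncation to a Levi subgroup takes $T(\lambda)$ to the corresponding indecomposable tilting module [D]. So the lower bound of Theorem 1.4 holds for every $G$ whose Dynkin diagram contains $A_{n-1}$. In each classical series, the best exponent of $\log N$ thus grows linearly with the rank.

### 1.4. Structure of the paper

Section 2: We recall the coherent model and prove a truncation formula along each nilpotent orbit. Section 3: We derive the recursive inequality and solve it. Section 4: We prove the lower bound for $SL_n$ and state a conjecture for the other types.

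## 2. Tilting modules along nilpotent orbits

### 2.1. Representation theory background

Let $K$ be reductive, with component group of order prime to $p$. A module is tilting if its restriction to $K^\circ$ is tilting. We have $K^b(\operatorname{Tilt}K)\cong D^b(\operatorname{Rep}K)$.

For indecomposable $T$, let $h^i_T(C)$ be the multiplicity space of $T$ in $C^i$. This is a cohomological functor: it is computed by reducing any representing complex of tilting modules modulo the radical and taking cohomology. We use the following standard facts; see [J, II.6.20 and II.E] and [Gr].

- **(M1)** The function $\|\cdot\|$ is additive on direct sums, subadditive in triangles, and submultiplicative under tensor products. The weights of $C^i$ lie in the convex hull of those of $H^*(C)$. If $K$ is connected and $\mu$ is a maximal weight of $H^*(C)$, then $T(\mu)$ occurs $\dim H^i(C)_\mu$ times in $C^i$.
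- **(M2)** A module with weights of norm at most $x$ has its minimal complex in degrees $|i|\le cx/p$. Only the restrictions of the weights to the derived group matter.
- **(M3)** If the weights of $H^*(C)$ have norm at most $x$, then $\|C\|\le|K/K^\circ|\cdot\dim H^*(C)\cdot f_K(x)$.

The last holds because $C$ is a summand of $\operatorname{Ind}_{K^\circ}^KC$.

For graded complexes, the *total degree* is the sum of the cohomological and internal degrees. The shift $\{1\}$ lowers the first and raises the second by one. We write $C\le0$ if the minimal complex lies in total degrees $\le0$, and similarly $C\ge0$. If both hold, $C$ is *pure*. We put
$$\operatorname{Hom}^i(X,Y)=\bigoplus_n\operatorname{Hom}(X,Y\{n\}[i]).$$
An object is *built from* others if it is an iterated extension of their shifts.

### 2.2. Recollection of the coherent model

Let $B$ be the negative Borel subgroup. Grade $k[\mathfrak g]$ with the linear functions in degree $2$. For a parabolic subgroup $Q\supset B$, put
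$$\mathcal D_Q=D^b\operatorname{Coh}^{G\times\mathbb G_m}(T^*(G/Q)),\qquad\mathcal D=\mathcal D_B.$$
Let $\pi$ be the moment map to $\mathfrak g$, and write $\mathcal H(X,Y)=R\pi_*R\mathcal Hom(X,Y)$. We need four known results.

**(C1)** [AR, Theorems 1.1 and 1.2]. There is a triangulated functor $F$ from $\mathcal D_Q$ to the derived category of a sum of blocks of $G$, such that $F\{1\}\cong F$ and
$$\operatorname{Hom}^i(X,Y)\cong\operatorname{Hom}(FX,FY[i]),\qquad F(X\otimes M)\cong FX\otimes M^{(1)}$$
for $G$-modules $M$. By its construction, $F(\mathcal O\otimes M)\cong R\operatorname{Ind}_Q^G(\mathrm{St}_Q\otimes M^{(1)})$ for complexes $M$ of $Q$-modules. Here $\mathrm{St}_Q$ is the Steinberg module of the Levi factor, and $\mathrm{St}_B=k$. The translation functors lift to functors $\Pi_Q:\mathcal D\to\mathcal D_Q$ and $\Pi^Q:\mathcal D_Q\to\mathcal D$. These are given by a correspondence over $\mathfrak g$, and are biadjoint up to shifts $\{n\}$.

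**(C2)** [AH1]. Call $X$ *parity* if $FX$ is a tilting module. Parity objects generate $\mathcal D_Q$. Hence each object is represented by a minimal complex of parity objects, and $F$ carries this to a minimal complex of tilting modules.

**(C3)** [BR, AHR]. The extended affine braid group acts on $\mathcal D$, with the weight lattice acting by line bundles. For each simple affine reflection $s$ there is a self-adjoint functor $\Xi_s$. Up to shifts, the corresponding braid generator and its inverse are cones of maps between $\Xi_s$ and the identity. The length zero elements give autoequivalences $\Xi_\omega$ of finite order. All these functors are given by kernels over $\mathfrak g$, are defined integrally after inverting small primes, and restrict to Slodowy slices. The indecomposable parity objects are the indecomposable summands of the *Bott–Samelson objects* $\Xi\cdots\Xi\,\mathcal O\{n\}$.

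We take the last statement as the definition of parity objects in characteristic zero. There, every summand $X$ of $\Xi_s$ applied to a parity object satisfies $\Xi_sX\cong X\{1\}\oplus X\{-1\}$.

**(C4)** [BM]. There is an equivariant tilting bundle on $T^*(G/B)$, defined integrally after inverting small primes, which has $\mathcal O$ as a summand. Its endomorphisms form a finite $k[\mathfrak g]$-algebra $A$ of finite global dimension. It identifies $\mathcal D$ with the derived category of equivariant $A$-modules, compatibly with restriction to open sets and slices. In characteristic zero the following hold.

1. The restriction of $A$ to a Slodowy slice is graded Morita equivalent to a Koszul algebra [BM, §§5.3–5.5].
2. Up to shifts, the indecomposable parity objects are the perverse minimal extensions of the simple equivariant $A$-modules on nilpotent orbits [Be], [BM, §6.2].

We will regard objects of $\mathcal D$ as complexes of $A$-modules on $\mathfrak g$.

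### 2.3. Slices and degrees

Fix a nilpotent element $e$, with orbit $O$ and Slodowy slice $S$. Let $\phi$ be the associated cocharacter, so that $\phi(t)e=t^2e$. The stabilizer of $e$ in $G\times\mathbb G_m$ is $(H\times\mathbb G_m)\ltimes Z^u$. Here $H=H_e$, the group $Z^u$ is unipotent, and $\mathbb G_m$ is embedded by $t\mapsto(\phi(t),t)$. Internal degrees on $S$ refer to this copy of $\mathbb G_m$. The generators of $k[S]$ have degree at least $2$, and $\mathfrak u=\operatorname{Lie}Z^u$ has positive degrees.

Let $U\supset O$ be the complement in $\mathfrak g$ of a closed union of nilpotent orbits. Assume that $O$ is closed in $U$, and put $U'=U\setminus O$. Then $S\subset U$ and $S\cap O=\{e\}$. Restriction $\mathcal M\mapsto\mathcal M_S$ is exact on equivariant sheaves. A graded $H$-module $L$, with $Z^u$ acting trivially, gives a vector bundle on $O$ and so a sheaf $i_*L$ on $U$.

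**Lemma 2.1.** *Let $\mathcal M$ be an equivariant coherent complex on $U$ supported on $O$.*

1. *It has a functorial filtration whose graded pieces are the $i_*(\mathcal M_S)_j$, with the larger $j$ as subobjects.*
2. *If $\mathcal M_S\le0$, then $R\Gamma(U,\mathcal M)^G$ vanishes in positive total degrees.*
3. *If $\mathcal M_S$ has only negative internal degrees, then $R\Gamma(U,\mathcal M)^{G\times\mathbb G_m}=0$.*

*Invariants are understood in the derived sense.*

*Proof.* The simple sheaves supported on $O$ are the $i_*L$ with $L$ simple. Both the ideal of $O$ and the group $Z^u$ raise degrees. So an extension of simple sheaves splits when the subobject has smaller degree than the quotient. Both also act trivially on a sheaf concentrated in one degree. This gives an exact filtration on sheaves supported on $O$. Their derived category is the category of complexes supported on $O$, which proves (1).

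The invariant cohomology of $i_*L$ is $R\Gamma(H,R\Gamma(Z^u,k)\otimes L)$. Since $R\Gamma(Z^u,k)$ has nonpositive internal degrees, (3) follows.

For (2), it suffices to show $R\Gamma(Z^u,k)\le0$. The Hochschild complex has a filtration, finite in each internal degree, whose associated graded has cohomology
$$\Lambda\Big(\bigoplus_{r\ge0}\mathfrak u^{*(r)}\Big)\otimes\operatorname{Sym}\Big(\bigoplus_{r\ge1}\mathfrak u^{*(r)}\Big).$$
The generators have cohomological degrees $1$ and $2$ respectively [J, I.4.27 and I.9]. For large $p$, the module $\Lambda\mathfrak u^*$ is tilting and lies in total degrees $\le0$. Each generator with $r\ge1$ contributes at most $2-p^r$ to the total degree. By (M2), it contributes at most $cp^{r-1}$ to the top degree of the minimal complex. The sum is negative for large $p$. ∎

### 2.4. Purity

Write $\mathcal D_U$ for the equivariant derived category of $A$-modules on $U$, and $\mathcal D_O$ for the subcategory supported on $O$. The quotient is $\mathcal D_{U'}$. Write $R\operatorname{Hom}_S(X,Y)$ for $R\operatorname{Hom}_{A_S}(X_S,Y_S)$, a graded complex of $H$-modules.

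The resolved slice has a symplectic form of degree $2$. So when $X\in\mathcal D_O$, Serre duality identifies $R\operatorname{Hom}_S(X,Y)^*$ with $R\operatorname{Hom}_S(Y,X)$, up to a shift $\{n\}$.

**Proposition 2.2.** *There is an equivariant $A$-module $E$ on $O$ with the following properties.*

1. *Its fibre is a semisimple $A_e$-module containing every simple module. The algebra $R$ of endomorphisms of this fibre lies in degree $0$, is $H$-tilting, and has an invariant separability idempotent.*
2. *The module $E_S$ has an equivariant projective cover $\mathcal Q$. The endomorphism algebra of $\mathcal Q$ is nonnegatively graded, with degree zero part $R$.*
3. *The complexes $R\operatorname{Hom}_S(E,E)$ and $R\operatorname{Hom}_S(E,\mathcal O)$ are pure.*
4. *For each functor $\Xi$ in (C3), $\Xi E_S$ is a summand of a finite sum of objects $E_S\otimes M\{n\}$, with $M$ tilting. The weights of $M$ and the shifts $n$ are bounded independently of $p$.*

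*Proof.* First work in characteristic zero. By (C4.1), the simple $A_e$-modules have gradings for which all their Ext groups over $A_S$ lie in total degree $0$. The resolved slice is connected, so this normalization is unique up to a common shift. In particular it is $H$-invariant. Since $\mathcal O$ restricts to an indecomposable projective module, we may fix the common shift so that the head of that module is normalized.

Consider a simple equivariant $A$-module on $O$. Its fibre is killed by the radical of $A_e$. The action of $Z^u$ on $A_e/\operatorname{rad}$ is inner, and lifts canonically to the simple modules. On their multiplicity spaces, the $Z^u$-invariants and their homogeneous parts define equivariant submodules. So the fibre is a sum of normalized simple modules, all with the same shift, which we may take to be zero.

Let $E$ be a finite sum of such modules in which every simple $A_e$-module occurs. Then (1)–(3) hold.

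By (C3) and (C4.2), $\Xi_sE$ is a sum of shifted simple equivariant modules $E'$ satisfying $\Xi_sE'\cong E'\{1\}\oplus E'\{-1\}$. On the slice we therefore have
$$0\ne\operatorname{Hom}^0(\Xi_sE,E')\cong\operatorname{Hom}^0(E,E')^{\oplus2}.$$
So $E'$ is normalized up to a shift $\{n\}$. This gives (4) for $\Xi_s$.

The equivalence $\Xi_\omega$ permutes the simple modules up to shifts. By uniqueness of the normalization, it changes all their total degrees by the same amount. This amount is zero, because $\Xi_\omega$ has finite order.

We have used finitely many objects, morphisms and finite-dimensional Ext groups. They are all defined over a ring of algebraic integers with finitely many primes inverted, and can be reduced modulo all large $p$. The finitely many $H$-modules which occur are then tilting by (M2). ∎

**Corollary 2.3.** *For every parity object $X\in\mathcal D$ and every $e$, the complexes $R\operatorname{Hom}_S(E,X)$ and $R\operatorname{Hom}_S(X,E)$ are pure.*

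*Proof.* The first is pure for $X=\mathcal O$. By adjunction and Proposition 2.2(4), this property is preserved by each $\Xi$. It also passes to summands. The second follows by Serre duality. ∎

Let $\mathcal A$ be the category of $H$-equivariant $R$-modules. Every $M\in\mathcal A$ is naturally a summand of $R\otimes M$. So objects of $D^b(\mathcal A)$ have minimal complexes whose terms are $H$-tilting, and (M3) holds with an extra factor $\dim R$.

Put $\iota(M)=E\otimes_RM$. Let $\Gamma X=R\operatorname{Hom}_{A_S}(\mathcal Q,X_S)$. Let $\Gamma^!X$ be its local cohomology at $e$, and let $\widehat\Gamma X$ be its cohomology on $S\setminus e$. In each internal degree $j$ we have a triangle in $D^b(\mathcal A)$,
$$\Gamma^!_jX\longrightarrow\Gamma_jX\longrightarrow\widehat\Gamma_jX\longrightarrow.\tag{2.1}$$
Minimal complexes of these three objects are always taken in $\mathcal A$. Note that $\Gamma\iota=\mathrm{id}$, and that $\widehat\Gamma X$ depends only on $X|_{U'}$.

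Let $\mathcal P\subset\mathcal D_O$ consist of sums of objects $\iota(T)\{n\}$ with $T\in\mathcal A$ tilting.

**Lemma 2.4.** *Let $X,Y\in\mathcal D$ be parity objects.*

1. *On $U$, the groups $\operatorname{Hom}^i(\mathcal P,X)$, $\operatorname{Hom}^i(X,\mathcal P)$ and $\operatorname{Hom}^i(\mathcal P,\mathcal P)$ vanish for $i>0$.*
2. *The category $\mathcal P$ is the heart of a bounded weight structure on $\mathcal D_O$. If $X|_{U'}=0$, then $X|_U\in\mathcal P$.*
3. *The restriction $\operatorname{Hom}^0_U(X,Y)\to\operatorname{Hom}^0_{U'}(X,Y)$ is surjective.*

Concretely, (2) says that each $Z\in\mathcal D_O$ fits into triangles $Z_{\ge i}\to Z\to Z_{<i}$. Here $Z_{\ge i}$ is an iterated extension of objects in $\mathcal P[-l]$ with $l\ge i$, and similarly for $Z_{<i}$.

*Proof.* The object $\iota(T)$ is a summand of $E\otimes T$. So (1) follows from purity and Lemma 2.1(2).

Every simple equivariant $A$-module on $O$ is a shift of some $\iota(M)$. Hence $\mathcal P$ generates $\mathcal D_O$, and (2) follows from (1) and [Bon, Theorem 4.3.2].

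For (3), represent a morphism on $U'$ by a diagram $X\to Y'\leftarrow Y$, with $Z=\operatorname{cone}(Y\to Y')\in\mathcal D_O$. By (1), the map $X\to Z$ factors through $Z_{\ge0}$, and the map $Z_{\ge0}\to Z$ lifts to $Y'$. Subtract the resulting composite $X\to Z_{\ge0}\to Y'$, which vanishes on $U'$. The remaining map lifts to $Y$. ∎

Apply (3) one orbit at a time. An indecomposable parity object restricts on $U$ to zero or to an indecomposable object. When the restrictions are nonzero, a map between such objects is invertible if its restriction is invertible.

### 2.5. The truncation formula

**Proposition 2.5.** *Let $X\in\mathcal D$ be an indecomposable parity object with $X|_{U'}\ne0$. The terms of the minimal complex of $\Gamma X$ are exactly the terms of the minimal complex of $\widehat\Gamma X$ in nonnegative total degree. In particular,*
$$\|\Gamma_jX\|\le\|\widehat\Gamma_jX\|.$$

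*Proof.* Fix $j$, and let $I$ be the ideal of $O$ in $U$. For large $l$, put
$$Z=X\otimes^L\mathcal O_U/I^l,\qquad Z'=R\mathcal Hom(\mathcal O_U/I^l,X).$$
These lie in $\mathcal D_O$. Applying $\Gamma_j$ to $Z'\to X\to Z$ gives the first map of (2.1), followed by an isomorphism.

By Lemma 2.4(1), the map $X\to Z$ factors through $Z_{\ge0}$. So $\Gamma_jX$ is a summand of $\Gamma_jZ_{\ge0}$, and $\Gamma_jX\ge0$. Similarly $Z'\to X$ factors through $Z'_{\le0}$. Applying $\Gamma_j^!$ gives $\Gamma^!_jX\le0$.

Index the functors $h_T^i$ by total degree. By the long exact sequence of (2.1), it remains to show that $h^0_T\Gamma_j^!X\to h^0_T\Gamma_jX$ vanishes for every indecomposable $T$.

The weight structure provides maps $P'\to Z'_{\le0}$ and $Z_{\ge0}\to P$, with $P,P'\in\mathcal P$, which are respectively surjective and injective on $h^0_T\Gamma_j$. If our map were nonzero, then $P'\to X\to P$ would be nonzero on $h_T^0\Gamma_j$. One of its components between indecomposable summands would then be an isomorphism. So $X|_U$ would have a nonzero summand supported on $O$. This is impossible, since $X|_U$ is indecomposable and $X|_{U'}\ne0$. ∎

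## 3. The upper bound

### 3.1. Cohomology of punctured slices

Say that an equivariant complex on $\mathfrak g$ has *width* at most $x$ if the weights and internal degrees of its derived fibre at $0$ are bounded by $x$. It is then built from objects $\mathcal O_{\mathfrak g}\otimes M$, where the modules $M$ obey the same bounds and have the same total dimension as that fibre.

**Lemma 3.1.** *Let $\mathcal M$ be supported on the nilpotent cone and have width at most $x$, where $x\ge2$. Suppose that its derived fibres at points of $U'$ have dimension at most $r$. Then, for $|j|\le cx$,*
$$\dim H^*(S\setminus e,\mathcal M_S)_j\le x^Cr.$$

The estimate does not involve the fibres outside $U'$. The proof uses a truncation argument in the style of Orlov [O].

*Proof.* Call a complex on $\mathfrak g$ *small* if its width and the dimension of its fibre at $0$ are at most $x^C$. The constant may increase a bounded number of times. For a small complex, the cohomology in question has dimension at most $x^C$. So it suffices to build $\mathcal M|_{U'}$ from at most $x^Cr$ restrictions of small complexes.

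We prove this statement for every open set of the kind considered in Section 2.3, adding one orbit at a time. Off the nilpotent cone there is nothing to prove. For the inductive step we reuse the notation $U=U'\cup O$.

*Step 1. A simple sheaf $i_*L$ with weights and degree at most $x^C$ is the restriction of a small complex.*

The matrix coefficients of $L$ are restrictions of functions on $G\times\mathbb G_m$ of polynomially bounded degree. So $L$ is a subquotient $M_1/M_2$, over the stabilizer, of a graded $G$-module $M$ with polynomially bounded dimension and weights. Put
$$\mathcal F_i=\{f\in k[\mathfrak g]\otimes M:\ f(g\cdot e)\in gM_i\text{ for all }g\in G\}.$$
Then $\mathcal F_1/\mathcal F_2$ restricts on $U$ to $i_*L$.

Consider the submodule of $k[\mathfrak g\times G]\otimes M$ generated by $gM_i$ and the ideal of the graph $\{(g\cdot e,g)\}$. The module $\mathcal F_i$ is obtained from it by eliminating the coordinates of $G$. The number of variables is fixed. So the degrees in a Gröbner basis are polynomially bounded in the rank and the input degrees [Li]. Applying the same bound to the successive syzygies, of which there are at most $\dim\mathfrak g$, shows that $\mathcal F_1/\mathcal F_2$ is small.

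*Step 2. Extension across $O$.*

Suppose that $\mathcal M|_{U'}$ is built from small complexes $\mathcal K_i$. Choose $n\le x^C$ exceeding the degrees of all generators in the minimal free resolutions of $\mathcal M_S$ and the $(\mathcal K_i)_S$.

Let $\mathcal K$ be any of these complexes. Applying Lemma 2.1(1) to $\mathcal K\otimes^L\mathcal O_U/I^l$, for large $l$, gives a triangle
$$\mathcal K^{\ge n}\to\mathcal K\to\mathcal K^{<n}$$
on $U$. On $S$ this is truncation by internal degree, and the last term is supported on $O$.

The complex $\mathcal K^{\ge n}_S$ has a free resolution with generators in degrees $\ge n$. Its local cohomology at $e$ lies in degrees $<n$. So for any two such objects, the local cohomology of $R\mathcal Hom$ along $O$ has only negative degrees. By Lemma 2.1(3) and passage to the limit, restriction to $U'$ is fully faithful on the triangulated category they generate. Hence $\mathcal M^{\ge n}$ is built from the $\mathcal K_i^{\ge n}$ in the same way as on $U'$.

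Finally, $\mathcal K^{<n}$ is built from simple sheaves as in Step 1. Their number is at most $x^C$ times the dimension of the derived fibre of $\mathcal K$ at $e$. This completes the induction. ∎

### 3.2. Deriving the recursive inequality

For $X\in\mathcal D$, define
$$r_e(X)=\dim H^*R\operatorname{Hom}_S(E,X).$$
Let $r_U(X)$ be the sum of these numbers over the nilpotent orbits in $U$.

**Lemma 3.2.** *Let $X$ have width at most $x$, where $x\ge C$.*

1. *We have $r_e(X)\le C\sum_{|j|\le cx}\|\Gamma_jX\|$.*
2. *For $|j|\le cx$, we have $\|\widehat\Gamma_jX\|\le x^Cf_H(cx)\,r_{U'}(X)$ and $\|\Gamma_jX\|\le x^Cf_H(cx)\,r_0(X)$.*
3. *We have $\dim H^*(FX)\le Cr_0(X)$.*

*Proof.* (1) Use a finite projective resolution of $E_S$. We can compute $R\operatorname{Hom}_S(E,X)$ from either $\Gamma X$ or $\Gamma^!X$. The first has degrees at least $-cx$, and the second has degrees at most $cx$.

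(2) The complex $A_S\otimes^L_{k[S]}k$ is built from finitely many simple modules. So the derived fibre of $X$ at $e$ has dimension at most $Cr_e(X)$, and likewise at every other orbit. Also, $\mathcal Q$ is a summand of $A_S\otimes M$ for a fixed graded $H$-module $M$.

Lemma 3.1 now bounds the dimension of $H^*\widehat\Gamma_jX$ by $x^Cr_{U'}(X)$. A free resolution on $\mathfrak g$ bounds the dimension of $H^*\Gamma_jX$ by $x^Cr_0(X)$. The same resolution bounds the weights of both by $cx$. Apply (M3).

(3) Take $e=0$. Resolving by increasing internal degree builds $X$ from objects $\mathcal Q\otimes_RM$. By Serre duality, the total dimension of the modules $M$ is at most $Cr_0(X)$. Each such object is a summand of $\mathcal Q\otimes M$, whose image under $F$ is $F\mathcal Q\otimes M^{(1)}$. ∎

**Proposition 3.3.** *Let $W^\bullet$ be the minimal parity complex of $X\in\mathcal D$. Suppose that $X$ and all the $W^i$ have width at most $x$, where $x\ge C$. Then*
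$$\|FX\|\le x^C\,r_0(X)\prod_ef_{H_e}(cx).$$

*Proof.* Put $\sigma_U=\sum_ir_U(W^i)$. For $U=U'\cup O$, write $W^i=P^i\oplus Y^i$, where $P^i$ collects the indecomposable summands which vanish on $U'$. By Lemma 2.4(2), $P^i|_U\in\mathcal P$.

Fix $j$ and an indecomposable tilting object $T\in\mathcal A$. The filtration of $X$ by the $W^i$ gives a spectral sequence
$$E_1^{i,l}=h^l_T\Gamma_jW^i\ \Longrightarrow\ h_T^{i+l}\Gamma_jX,$$
with $l$ the total degree. The contribution of the $P^i$ lies in row $0$. By minimality, $d_1$ has no component from this contribution to itself. Every higher differential meeting row $0$ has its other end in a different row.

Let $a$ and $b$ be the total dimensions contributed by the $P^i$ and the $Y^i$. Then $d_1$ has rank at most twice the dimension of the $Y$-contribution to row $0$. The higher differentials remove from row $0$ at most the dimension of the other rows. So $a\le\dim h_T^*\Gamma_jX+3b$. Multiplying by $\dim T$ and summing gives
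$$\sum_i\|\Gamma_jP^i\|\le\|\Gamma_jX\|+3\sum_i\|\Gamma_jY^i\|.$$

By Proposition 2.5, $\|\Gamma_jY^i\|\le\|\widehat\Gamma_jY^i\|$. Parts (1) and (2) of Lemma 3.2 now give
$$\sigma_U\le x^Cf_H(cx)\big(\sigma_{U'}+r_0(X)\big).$$
Start off the nilpotent cone, where $\sigma=0$, and add all the orbits. By Lemma 3.2(3), $\|FX\|=\sum_i\dim FW^i\le C\sigma_{\mathfrak g}$. ∎

*Proof of Theorem 1.3.* Consider a line bundle $X=\mathcal O(\nu)$. By (C3), it is built from Bott–Samelson objects with at most $c|\nu|+c$ factors and with shifts $\{n\}$ satisfying $|n|\le c|\nu|+c$. The terms $W^i$ are sums of summands of these objects.

Apply Proposition 2.2(4) at $e=0$. Each functor $\Xi$ enlarges the weights and degrees of $R\operatorname{Hom}_{\mathfrak g}(E,-)$ by at most a constant independent of $p$. The fibre at $0$ is built from summands of this complex tensored with fixed modules. So Proposition 3.3 applies with $x=c|\nu|+C$. Moreover $r_0(\mathcal O(\nu))\le x^C$, since $E$ is a fixed complex with projective support.

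Now let $|\lambda|\le N$. Write $L(\lambda)=L(\lambda_0)\otimes L(\lambda_1)^{(1)}$, with $\lambda_0$ restricted and $|\lambda_1|\le N/p$. There are finitely many $\lambda_0$, so
$$\|L(\lambda)\|\le C\,\|F(\mathcal O\otimes L(\lambda_1))\|.$$
The bundle on the right is filtered by at most $N^C$ line bundles $\mathcal O(\nu)$ with $|\nu|\le N/p$. The theorem follows. ∎

### 3.3. Solving the recursion

*Proof of Theorem 1.2.* Induct on the rank. Let $e\ne0$. The simple modules of $H_e^\circ$ are tensor products of a character and simple modules for covers of its simple factors. So induction gives $\log f_{H_e}(N)=O((\log N)^{d(G)})$.

For $p>2c$, Theorem 1.3 becomes
$$\log f_G(N)\le\log f_G(N/2+C)+C(\log N)^{d(G)}.$$
After $O(\log N)$ iterations, the argument of $f_G$ is bounded. ∎

## 4. The lower bound

### 4.1. Tilting modules on the minimal orbit

We begin with an estimate which holds for every $G$.

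**Lemma 4.1.** *Fix $X_0\in\mathcal D$ and $l\in\mathbb Z$. For every parity object $W\in\mathcal D$, the terms of total degree $l$ in the minimal complex of $R\Gamma(\mathfrak g\setminus0,\mathcal H(X_0,W))$ have total dimension at most $C\dim FW$. The constant depends on $X_0$ and $l$.*

*Proof.* Take $e=0$. By Lemma 2.4(1), there are no positive degree morphisms in either direction between $E$ and parity objects. So $E$ is parity.

Regard the pure complex $R\operatorname{Hom}_{\mathfrak g}(E,W)$ as a $G$-module. By (C1), it represents the same functor as $\operatorname{Hom}_{G_1}(FE,FW)^{(-1)}$. Its dimension is therefore at most $C\dim FW$.

The derived fibre of $\mathcal H(X_0,W)$ at $0$ is $R\operatorname{Hom}_{\mathfrak g}(Z,W)$, for a fixed object $Z$ supported at $0$. Since $Z$ is built from $\mathcal P$, this fibre has a minimal complex of dimension at most $C\dim FW$, in total degrees between $-C$ and $C$.

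The complex in the statement is built from the terms of this fibre tensored with $R\Gamma(\mathfrak g\setminus0,\mathcal O)$. The latter consists of $\operatorname{Sym}^d\mathfrak g^*$ in total degree $2d$, and its dual in total degree $-2d-\dim\mathfrak g-1$. By (M2), the minimal complexes of these modules extend at most $d$ degrees in either direction. So only boundedly many $d$ contribute to degree $l$. ∎

From now on $G=SL_n$, with $n=m+2\ge4$. Let $P\subset Q$ be the parabolic subgroups with block sizes $(1,m,1)$ and $(m+1,1)$. Let $e$ be the lower left matrix unit, so that $O$ is the minimal orbit. The moment map of $T^*(G/Q)$ is an isomorphism over $O$, and $O/\mathbb G_m=G/P$.

The group
$$H=\{\operatorname{diag}(z,g,z):z^2\det g=1\}$$
is a double cover of $GL_m$. Its weights lie in $\mathbb Z^m\cup(\mathbb Z+\frac12)^m$. We write $V$ for its natural module of dimension $m$, and $\nu+t$ for the weight obtained by adding $t$ to every coordinate of $\nu$.

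Let $T$ be an $H$-module with weights in $(\mathbb Z+a)^m$, and let $b\in\mathbb Z+a$. We write $(a;T;b)$ for the corresponding module for the Levi factor of $P$, with weights $(a,\nu,b)$ modulo $(1,\dots,1)$. In the fibre at $e$ it restricts to
$$T\otimes{\det}^{-(a+b)/2},\quad\text{in internal degree }b-a.\tag{4.1}$$

**Lemma 4.2.** *Taking the fibre at $e$ gives a bijection between*

- *indecomposable parity objects of $\mathcal D_Q$ which are nonzero on $O$, up to shifts $\{n\}$, and*
- *indecomposable tilting $H$-modules.*

*These fibres are pure, and minimal complexes are sent to minimal complexes.*

*Proof.* Let $W,W'\in\mathcal D_Q$ be parity. By the translation principle, $W'$ is a summand of $\Pi_QX$ for a parity object $X\in\mathcal D$. By adjunction,
$$\mathcal H(W',W)\text{ is a summand of }\mathcal H(X,\Pi^QW)\{n\}.\tag{4.2}$$
So by Lemma 2.4(3), restriction to $O$ is full on parity objects of $\mathcal D_Q$.

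The module $F\mathcal O=\nabla((p-1)(m,m-1,\dots,0,0))$ has minimal highest weight in its linkage class. So $\mathcal O\in\mathcal D_Q$ is parity, and we may take $W'=\mathcal O$ in (4.2). The restriction of $\Pi^QW$ to $\mathfrak g\setminus0$ lies in $\mathcal P$. By Corollary 2.3, the fibre of $W$ is pure.

By Lemma 2.1(1) and (2), $W|_O$ is the direct sum of the bundles attached to the graded pieces of its fibre. Fullness now gives indecomposability, injectivity, and preservation of minimal complexes.

For surjectivity, extend the bundle attached to a tilting module $T$ to any object of $\mathcal D_Q$. The fibre of its minimal parity complex is $T$. ∎

For indecomposable $T$, let $W_T$ be the corresponding parity object, and define
$$\tau(T)=\min(\dim FW_T,\ \dim FW_{T^*}).$$
Extend $\tau$ additively to tilting modules, and put $\|C\|_\tau=\sum_i\tau(C^i)$. This is subadditive in triangles, and $\tau(T^*)=\tau(T)$.

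The module $T(\nu)$ occurs in the minimal complex of the fibre of $\mathcal O\otimes\operatorname{Ind}_P^Q(\nu_1;T(\nu);-\nu_1)$. By (C1), (M1) and Lemma 4.2, the weights of $FW_{T(\nu)}$ are $O(|\nu|+1)$. Thus
$$1\le\tau(T(\nu))\le t_G(C|\nu|+C).\tag{4.3}$$

Let $\delta=(m-1,\dots,1,0)$. For a power $q$ of $p$, put $\mathrm{St}(q,u)=\nabla((q-1)\delta+u)$. Define
$$\Phi T=\mathrm{St}(p,0)\otimes T^{(1)}\otimes{\det}^{-(p-1)m/2}.$$
This functor is an equivalence onto a sum of blocks. It preserves minimal complexes, and
$$\Phi T(\nu)=T\big(p\nu+(p-1)(\delta-m/2)\big).$$

**Proposition 4.3.** *Let $T$ be a tilting $H$-module with weights in $(\mathbb Z+a)^m$. Decompose $M=R\operatorname{Ind}_P^Q(a;T;-a)$ under the Levi factor of $P$ as $\bigoplus_{d\in\mathbb Z}(a-d;M(d);-a)$. If*
$$|2(p-1)a+d+k|\le2p,\tag{4.4}$$
*then*
$$\tau\big(M(d)^k\otimes{\det}^{d/2}\big)\le C\,\tau(\Phi T).$$

*Proof.* The Andersen–Haboush identity [J, II.3.19] and (C1) give two descriptions of one complex of $G$-modules:
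$$Y=R\operatorname{Ind}_P^G\big(pa+(p-1)m;\ \mathrm{St}(p,0)\otimes T^{(1)};\ -pa\big)\cong F(\mathcal O\otimes M).$$
Put $i=k+d-2a$. By (4.1) and Lemma 4.2, the second description gives
$$\dim Y^i\ge\tau\big(M(d)^k\otimes{\det}^{d/2}\big).$$

For the opposite estimate we may assume that $T$ is indecomposable. Since $O/\mathbb G_m=G/P$, the first description identifies a shift of $Y$ with one internal degree of $R\Gamma(O,W_{\Phi T})$. By (4.1), the term $Y^i$ then has total degree
$$i+2pa+(p-1)m=2(p-1)a+d+k+(p-1)m.$$
This is bounded, by (4.4). Lemma 4.1, together with (4.2) for $W'=\mathcal O$, gives
$$\dim Y^i\le C\dim F\Pi^QW_{\Phi T}\le C\dim FW_{\Phi T}.$$

The diagram automorphism of $G$ replaces $(a;T;b)$ by $(-b;T^*;-a)$. It preserves $a-b$ and the dimensions of the terms of minimal complexes. So the same bound holds with $(\Phi T)^*$ in place of $\Phi T$. ∎

### 4.2. Two moves

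We draw two consequences from Proposition 4.3. The first says that when the weights are sufficiently negative, $\Phi^m$ absorbs a tensor factor at polynomial cost. Write $h_{\mathbf d}$ for the character of $\bigotimes_{i=1}^m\operatorname{Sym}^{d_i}V$.

**Lemma 4.4.** *Let $y\ge3m$. Let $T$ be a tilting $H$-module whose weights have all coordinates in $[-py,-y]$. Let $M$ be a polynomial tilting $GL_m$-module of degree $D\le y/10$, and write $\operatorname{ch}M=\sum b_{\mathbf d}h_{\mathbf d}$ with $b_{\mathbf d}\in\mathbb Z$. If an indecomposable module $T'$ occurs $\kappa\ge1$ times in $T\otimes M$, then*
$$\max\Big(1,\frac{\kappa}{\sum|b_{\mathbf d}|}\Big)\,\tau\big(T'\otimes{\det}^{D/2}\big)\le y^C\,\tau(\Phi^mT).$$

*Proof.* Put $\Sigma_d=\operatorname{Sym}^dV\otimes\det^{d/2}$. We claim that whenever $\sum d_i=D$,
$$\|T\otimes\Sigma_{d_1}\otimes\cdots\otimes\Sigma_{d_m}\|_\tau\le y^C\tau(\Phi^mT).\tag{4.5}$$
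This implies the lemma. Indeed, expand $\operatorname{ch}T\cdot h_{\mathbf d}$ in tilting characters. For some $\mathbf d$, the coefficient of $\operatorname{ch}T'$ is a nonzero integer of absolute value at least $\kappa/\sum|b_{\mathbf d}|$. The module $T'$ occurs at least that often in the corresponding minimal complex.

Let $T_0$ be an indecomposable summand of a term in the minimal complex of $X=T\otimes\Sigma_{d_1}\otimes\cdots\otimes\Sigma_{d_{m-1}}$. Put $d=d_m$. All weight coordinates of $T_0$ are at most $-y/2-d$.

By (M2), $T_0\otimes\operatorname{Sym}^dV$ has terms only in degrees $|k|\le cy$. For each such $k$, choose $a$ in the appropriate coset of $\mathbb Z$ satisfying (4.4). For large $p$ we have $a\ge-y/2$.

Thus $(a;T_0;-a)$ has a good filtration with $Q$-dominant highest weights, and its higher induction to $Q$ vanishes. Restriction to the big cell embeds the module $M(d)$ of Proposition 4.3 in $T_0\otimes\operatorname{Sym}^dV$. Since $a$ exceeds every weight coordinate of $T_0$ by at least $d$, the branching rule and the Pieri rule show that the characters agree. So this embedding is an isomorphism.

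Apply Proposition 4.3, and sum over $k$ and $T_0$. We obtain
$$\|X\otimes\Sigma_d\|_\tau\le Cy\,\|\Phi X\|_\tau.$$

Next, the component of $\mathrm{St}(p,0)\otimes\operatorname{Sym}^{pd}V$ in the Steinberg block is $\mathrm{St}(p,0)\otimes(\operatorname{Sym}^dV)^{(1)}$. Indeed, it has a good filtration, and the characters agree by Brauer's formula. It follows that $\Phi X$ is a summand of
$$\Phi T\otimes\Sigma_{pd_1}\otimes\cdots\otimes\Sigma_{pd_{m-1}}.$$

We have removed one tensor factor, and we repeat. After $l$ steps, all weight coordinates involved are at most $p^l(-y+m+3D/2)\le-p^ly/2$. So the argument applies again with $p^ly$ in place of $y$. After $m$ steps we obtain (4.5). ∎

The second move exchanges one coordinate of a weight. Put $\gamma=(p-1)/(p-2)$, and define a linear map $\mathsf x_j$ on $\mathbb R^m$ by
$$\mathsf x_j(\mu)_l=\mu_l-\gamma\mu_j\quad(l\ne j),\qquad\mathsf x_j(\mu)_j=(1-3\gamma)\mu_j.$$
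For dominant $\mu$, let $I(\mu)$ be the $H$-module induced from $\mu_1\boxtimes T(\mu_2,\dots,\mu_m)$, a module for the parabolic subgroup with block sizes $(1,m-1)$.

**Lemma 4.5.** *Let $\mu$ be dominant, with $|\mu_j|\ge2m$.*

1. *There is a dominant $\nu$, within distance $c$ of a permutation of $\mathsf x_j(\mu)$, such that $\tau(T(\mu))\le C\tau(\Phi T(\nu))$.*
2. *Suppose $j=1$ and $\mu_m>0$. For each $k$ there is a dominant $\nu$, within distance $c(\mu_1-\mu_m+1)$ of a permutation of $\mathsf x_1(\mu)$, such that $\tau(I(\mu)^k)\le C\tau(\Phi T(\nu))$.*

*Proof.* (1) Put $i=j-1$ if $\mu_j>0$, and $i=j$ otherwise. For an integer $d$, put $\eta=\mu-d/2$ and $a=\eta_j-i$. Then
$$2(p-1)a+d=2(p-1)(\mu_j-i)-(p-2)d.$$
Choose $d$ so that this has absolute value at most $p$. Then $|d-2\gamma\mu_j|\le c$.

Let $\lambda=(\lambda_0,\dots,\lambda_m)$ be the decreasing rearrangement of $(a-d,\eta)$. Our choice of $i$ ensures that $\lambda_i=\eta_j$. Put
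$$\nu=(\lambda_0+1,\dots,\lambda_{i-1}+1,\lambda_{i+1},\dots,\lambda_m).$$
This weight is dominant, and its coordinates are as claimed. The $GL_{m+1}$-weight $(a,\nu)$ is conjugate to $\lambda$ under the dot action.

Form $M$ from $T=T(\nu)$. The factor $\nabla(\nu)$ contributes $\pm\operatorname{ch}\nabla(\lambda)$ to the Euler characteristic of $M$. By the strong linkage principle [J, II.6.13], its cohomology has only weights $\le\lambda$, and the other factors of $T(\nu)$ contribute only smaller weights.

So $\eta$ is a maximal weight of $H^*M(d)$, with Euler multiplicity $\pm1$. By (M1), $T(\eta)$ occurs in $M(d)^k$ for some $0\le k\le m$. Now apply Proposition 4.3.

(2) By (M2), we may assume $|k|\le\mu_1-\mu_m$. Use the same construction with $i=0$, choosing $d$ so that $|2(p-1)a+d+k|\le p$. Then $d\ge\mu_1-\mu_m$, and $\nu=(\eta_2,\dots,\eta_m,a-d)$.

Here $M$ is a module, and $a-d$ is the smallest value taken by any of the first $m+1$ coordinates of its weights. After a permutation of coordinates, $M(d)$ is therefore the truncation of $M$ to the Levi subgroup $GL_m\times GL_1$. Truncation commutes with induction on these modules with good filtration [J, II.5.21]. It takes $T(\nu)$ to $T(\eta_2,\dots,\eta_m)$ [D]. So $M(d)=I(\eta)$, and Proposition 4.3 applies. ∎

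### 4.3. Iterating the moves

Let $g_m(N)$ be the maximum of $\|I(\mu)\|$ over dominant $\mu$ with $\mu_1-\mu_m\le N$. Fix a large constant $\beta$, depending only on $m$. Call a pair $(q,u)$ *admissible* if $q$ is a power of $p$, $u\in\frac12\mathbb Z$, and
$$\beta\le-u/q\le p^2\beta.$$

**Proposition 4.6.** *For each admissible $(q,u)$ with $q\ge C$, there is an admissible $(q',u')$ with $pq\le q'\le Cq$ and*
$$\tau(\mathrm{St}(q',u'))\ge q^{-C}\,g_m(q/2)\,\tau(\mathrm{St}(q,u)).$$

*Proof.* We first gain the factor $g_m(q/2)$, and then return to a Steinberg module in a bounded number of moves.

*Step 1. The gain.*

Choose $\mu^\circ$ with $\mu_1^\circ-\mu_m^\circ\le q/2$, and $k$, such that $\dim I(\mu^\circ)^k\ge g_m(q/2)/q$. Let $T$ be the dual of $I(\mu^\circ)^k$, twisted by a power of $\det^{1/2}$ to be chosen shortly.

Choose $0\le j<m$ so that $T\otimes V^{\otimes j}$ has a weight of the form $(z,\dots,z)$. This weight has the largest multiplicity, which is therefore at least $q^{-C}\dim T$.

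Put $M=V^{\otimes j}\otimes\mathrm{St}(q,0)$. The coordinates of any weight of $T\otimes V^{\otimes j}$ differ by less than $q$. By Brauer's formula, the component of $T\otimes M$ in the block of $\mathrm{St}(q,z)$ is a sum of copies of $\mathrm{St}(q,z)$. Their number is the multiplicity of the weight $(z,\dots,z)$.

The degree $D$ of $M$ is at most $m^2q$. By the Pieri and Jacobi–Trudi formulas, $\operatorname{ch}M$ has an expansion with $\sum|b_{\mathbf d}|\le m^m\,m!$. Choose the twist so that $z+D/2=u$. Lemma 4.4, with $y=-u/2$, gives
$$\tau(\Phi^mT)\ge q^{-C}g_m(q/2)\,\tau(\mathrm{St}(q,u)).$$

The functor $\Phi$ commutes with duality up to a determinant twist. By the Andersen–Haboush identity, it also preserves the class of modules $I(\mu)$. So $(\Phi^mT)^*=I(\mu)^k$ for some $\mu$. Put $y_0=-p^mu$. Every coordinate of $\mu$ is within $cy_0/\beta$ of $y_0$.

*Step 2. Separating the coordinates.*

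Apply the moves
$$\mathsf x_1,\mathsf x_1,\mathsf x_2,\mathsf x_2,\dots,\mathsf x_{m-1},\mathsf x_{m-1},$$
keeping the labels of the coordinates when we reorder them. Use Lemma 4.5(2) for the first move and Lemma 4.5(1) for the others. Each move is followed by $\Phi$, which multiplies the weight by $p$ up to a bounded error.

To see the effect, ignore the factors of $p$, set $\gamma=1$, and start from $(1,\dots,1)$. Two applications of $\mathsf x_j$ add $\mu_j$ to every other coordinate, and replace $\mu_j$ by $4\mu_j$. So the final coordinates are
$$2^{m-1},\qquad 2^{m-1}+2^l\quad(1\le l\le m-1).$$
Their differences are at least $2$. Each coordinate exchanged along the way has absolute value at least $1$.

The composite depends continuously on $\gamma$ and on the starting point. Take $\beta$ and $p$ large in terms of $m$, and put $y=p^{2m-2}y_0$. After dualizing, we obtain a dominant $\nu$ such that
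$$\tau(I(\mu)^k)\le C\tau(T(\nu)),\qquad-2^{m+1}y\le\nu_i\le-y,\qquad\nu_i-\nu_{i+1}\ge y.$$

*Step 3. Returning to a Steinberg module.*

Let $q_1$ be the largest power of $p$ not exceeding $y/(2\beta)$. Then $\nu=(q_1-1)\delta+\eta+\nu_m$ for a partition $\eta$ of size at most $m2^{m+1}y$. Write $\eta=\eta^1+\dots+\eta^J$, where each $\eta^i$ is a partition of size $D_i\le y/20$, and $J$ depends only on $m$.

Put $\nu'=\nu-\eta^1-D_1/2$. The module $T(\nu'+\eta^1)$ is a summand of $T(\nu')\otimes T(\eta^1)$. So Lemma 4.4, with $y/2$ in place of $y$, gives
$$\tau(T(\nu))\le y^C\tau(\Phi^mT(\nu')).$$
The highest weight on the right is $(p^mq_1-1)\delta+p^m(\eta^2+\dots+\eta^J)$ plus a multiple of $(1,\dots,1)$.

Remove the remaining partitions in the same way. After rescaling by the accumulated power of $p$, all coordinates remain in $[-py/2,-y/2]$. So Lemma 4.4 applies at each step. We end at $\mathrm{St}(q',u')$ with $q'=p^{mJ}q_1$. These bounds on the coordinates show that $(q',u')$ is admissible, and clearly $pq\le q'\le Cq$. The total loss in Steps 2 and 3 is at most $q^C$. ∎

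*Proof of Theorem 1.4.* The upper bound is Theorem 1.2. For the lower bound, induct on $n$ and put $\epsilon=\lfloor m/2\rfloor+1\ge2$. We first check that
$$\log g_m(N)\ge C^{-1}(\log N)^\epsilon$$
for large $N$.

For $m=2$ we have $I(\mu)=\nabla(\mu)$, and this is the dual of Lemma 1.1. For $m=3$, the module $\nabla(\mu_1,\mu_2)$ is a summand of the restriction of $I(\mu)$ to the Levi subgroup $GL_2$. Restriction preserves tilting modules, so the same bound holds. For $m\ge4$, the module $T(\mu)$ occurs in $I(\mu)^0$, and we use the theorem for $SL_m$.

Now iterate Proposition 4.6. We obtain admissible pairs $(q_i,u_i)$ with $p^i\le q_i\le C^{i+1}$. For large $s$,
$$\log\tau(\mathrm{St}(q_s,u_s))\ge\sum_{i<s}\big(C^{-1}i^\epsilon-C(i+1)\big)\ge C^{-1}s^{\epsilon+1}.$$
By (4.3), $\log t_G(C^s)\ge C^{-1}s^{\epsilon+1}$. Since $t_G$ is nondecreasing and $\epsilon+1=\lfloor n/2\rfloor+1$, the theorem follows. ∎

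### 4.4. The other types

Section 4 uses the centre of $H$ to place weights far from the origin while keeping their coordinates close together. Outside type $A$, the reductive centralizer of a minimal nilpotent element has finite centre, and we have not proved that Theorem 1.2 is sharp. We expect the same mechanism to operate.

**Conjecture 4.7.** *For every simple $G$ of rank at least two, $\log t_G(N)=\Theta\big((\log N)^{d(G)+1}\big)$.*

In types $C_2$ and $G_2$, this predicts that the exponent $3$ in Example 1.6 cannot be lowered.

## References

[AH1] P. Achar, W. Hardesty, *Co-t-structures on derived categories of coherent sheaves and the cohomology of tilting modules*, arXiv:2012.06098.

[AH2] P. Achar, W. Hardesty, *Silting complexes of coherent sheaves and the Humphreys conjecture*, arXiv:2106.04268.

[AHR] P. Achar, W. Hardesty, S. Riche, *On the Humphreys conjecture on support varieties of tilting modules*, Transform. Groups 24 (2019).

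[AMRW] P. Achar, S. Makisumi, S. Riche, G. Williamson, *Koszul duality for Kac–Moody groups and characters of tilting modules*, J. Amer. Math. Soc. 32 (2019).

[AR] P. Achar, S. Riche, *Reductive groups, the loop Grassmannian, and the Springer resolution*, Invent. Math. 214 (2018).

[Be] R. Bezrukavnikov, *Cohomology of tilting modules over quantum groups and t-structures on derived categories of coherent sheaves*, Invent. Math. 166 (2006).

[BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).

[BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

[Bod] E. Bodish, *Triple clasp formulas for $C_2$ webs*, arXiv preprint (2021).

[Bon] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).

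[D] S. Donkin, *On tilting modules for algebraic groups*, Math. Z. 212 (1993).

[El] B. Elias, *Light ladders and clasp conjectures*, arXiv:1510.06840.

[Er] K. Erdmann, *Symmetric groups and quasi-hereditary algebras*, in Finite Dimensional Algebras and Related Topics, Kluwer (1994).

[EHP] K. Erdmann, K. Hannabuss, A. Parker, *Bounding and unbounding higher extensions for $SL_2$*, J. Algebra 389 (2013).

[Gr] J. Gruber, *On minimal tilting complexes in highest weight categories*, arXiv:2207.11999.

[J] J. C. Jantzen, *Representations of Algebraic Groups*, second edition, Amer. Math. Soc. (2003).

[Je] L. T. Jensen, *Correction of the Lusztig–Williamson billiards conjecture*, arXiv:2105.04665.

[Li] Y. Liang, *Degree bounds for Gröbner bases of modules*, J. Symbolic Comput. 111 (2022).

[LW] G. Lusztig, G. Williamson, *Billiards and tilting characters for $SL_3$*, SIGMA 14 (2018).

[O] D. Orlov, *Derived categories of coherent sheaves and triangulated categories of singularities*, in Algebra, Arithmetic, and Geometry II, Birkhäuser (2009).
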